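\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Coverings and Extremal Flag Triangulations of 3--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite covers and the crushing of edges are used to prove a lower bound theorem for flag triangulations of closed 3--manifolds. It is shown that $f_1-5f_0+16\ge 16\beta_1$ over every field, as conjectured by Bibby, Odesky, Wang, Wang, Zhang and Zheng. The flag triangulations with $f_1-5f_0+16=0$ are also classified. This proves a conjecture of Lutz and Nevo in dimension three.
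\end{abstract}

\section{Introduction}

A simplicial complex is \emph{flag} if any set of pairwise adjacent vertices spans a simplex. Given a flag triangulation $L$ of a closed, connected 3--manifold, with $f_0$ vertices and $f_1$ edges, let
$$\gamma_2(L)=f_1-5f_0+16.$$
Davis and Okun \cite{DO} proved that $\gamma_2(L)\ge0$ for the 3--sphere, which is the Charney--Davis conjecture \cite{CD} in this dimension. For arbitrary simplicial triangulations the corresponding number is $f_1-4f_0+10$. It is at least $10\beta_1$ by work of Novik and Swartz \cite{NS} and Murai \cite{Mu}, and Walkup \cite{Wa} showed that it vanishes precisely for stacked spheres. Flag versions of these two theorems were conjectured by Bibby, Odesky, Wang, Wang, Zhang and Zheng \cite{B+} and by Lutz and Nevo \cite[Conjecture 6.1]{LN} respectively, in both cases with computational evidence. This paper proves both for 3--manifolds.

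One step, lifting $L$ to covers of the 3--manifold, is taken from Jaco, Rubinstein and Tillmann \cite{JRT}. They lift a triangulation to a cover, where the number of cells is multiplied by the degree and a sharper estimate is available, and they crush edges to analyse the extremal case. Here covers are used twice. The number $\gamma_2(L)$ is, up to a constant factor, the Euler characteristic of a 4--dimensional cube complex. In suitable finite covers of this complex, the first homology of any union of walls is negligible compared with the degree. This gives an inequality for $L$, which is then applied to the lifts of $L$ to covers of the 3--manifold.

\begin{theorem}\label{thm:bound}
Let $L$ be a flag triangulation of the closed, connected 3--manifold $M$, and let $\F$ be a field. Then
$$\gamma_2(L)\ge16\,\beta_1(M;\F).$$
Moreover, $\gamma_2(L)\ge16$ unless $M=S^3$.
\end{theorem}

The same covers constrain all induced subcomplexes of $L$, and when $\gamma_2(L)=0$ this is enough to determine $L$. To state the result, call an induced 4--cycle a \emph{square}, and an induced copy of the boundary of the 3--dimensional cross-polytope an \emph{octahedron}. Suppose each of two triangulations has a vertex whose link is an octahedron. An \emph{octahedral sum} is formed by deleting the open stars of these vertices and identifying the two links. An edge is \emph{crushed} by identifying its endpoints and flattening the tetrahedra that contain it. The number of these tetrahedra is its \emph{degree}.

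\begin{theorem}\label{thm:equality}
For a flag triangulation $L$ of a closed, connected 3--manifold, the following are equivalent:
\begin{enumerate}
\item $\gamma_2(L)=0$;
\item $L$ is obtained from suspensions of flag 2--spheres by octahedral sums;
\item $L$ can be reduced to the boundary of the 4--dimensional cross-polytope by successively crushing edges of degree four, with a flag 3--sphere at every stage.
\end{enumerate}
\end{theorem}

The equivalence of (1) and (3) is the conjecture of Lutz and Nevo for 3--spheres. They state it in all dimensions from three on, and the higher dimensions are not treated here. The proof shows that a flag 3--sphere with $\gamma_2=0$, other than the boundary of the cross-polytope, has an edge that can be crushed without losing the flag property. This is false for general flag 3--spheres; Venturello \cite{Ve} gives an example which moreover is not a suspension and whose only induced 2--spheres are vertex links.

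It was observed in \cite{B+} that the bound of Theorem \ref{thm:bound} is attained for every value of $\beta_1$. We thus obtain exact values for an infinite family.

\begin{corollary}\label{cor:exact}
For every $k\ge1$, the least value of $\gamma_2$ on flag triangulations of the connected sum of $k$ copies of $S^2\times S^1$ is $16k$.
\end{corollary}

The cube complex and the use of Mayer--Vietoris sequences along its walls come from \cite{DO}, where $\ell^2$--homology is used. For spheres, the second inequality of Proposition \ref{pro:ineq} below can also be extracted from that paper. Working with finite covers in order to allow all fields is in the spirit of Avramidi, Okun and Schreve \cite{AOS}. The closure operation in the proof of Lemma \ref{lem:thin} is familiar from the study of thick Coxeter groups \cite{BHS}.

\section{Lifting and crushing flag triangulations}

Let $L$ be a flag triangulation of the closed, connected 3--manifold $M$, with vertex set $V$. A subset $K\subseteq V$ is identified with the subcomplex it induces. Since $L$ is flag, the link $\lk v$ and the closed star $\st v$ of a vertex are induced, and every edge has degree at least four. A \emph{clique} is a possibly empty set of pairwise adjacent vertices. Let
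$$\kappa(K)=\sum_{\sigma}\Big(-\frac12\Big)^{|\sigma|},$$
where $\sigma$ runs over the cliques in $K$. This number is multiplicative under joins. It equals $2^{-j}$ for a clique with $j$ vertices, $1-k/4$ for an induced $k$--cycle with $k\ge4$, and $0$ for two non-adjacent vertices or a flag 2--sphere. The relations $f_2=2f_3$ and $f_3=f_1-f_0$ give $\gamma_2(L)=16\kappa(L)$. For $x\notin K$ we have
\begin{equation}\label{eq:add}
\kappa(K\cup\{x\})=\kappa(K)-\tfrac12\,\kappa(K\cap\lk x),
\end{equation}
and if no edge joins $K\setminus K'$ to $K'\setminus K$, then
\begin{equation}\label{eq:union}
\kappa(K\cup K')=\kappa(K)+\kappa(K')-\kappa(K\cap K').
\end{equation}

Let $P_K\subseteq[-1,1]^K$ be the cube complex consisting of the points $t$ for which $\{v:|t_v|<1\}$ is a clique, and write $P=P_V$. Forgetting coordinates defines a map $P\to P_K$. Every vertex of $P$ has link $L$, and $P$ is a 4--manifold away from its vertices.

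Suppose $X\to P$ is a finite cover with $D$ vertices. Let $X_K\subseteq X$ be the preimage of the set where $|t_v|=1$ for all $v\notin K$. Thus $X_\emptyset$ is the vertex set of $X$. Each clique $\sigma\subseteq K$ accounts for $D/2^{|\sigma|}$ cubes of $X_K$, so
\begin{equation}\label{eq:euler}
\chi(X_K)=D\,\kappa(K).
\end{equation}
The \emph{wall} $W_v\subset X$ is the preimage of $\{t_v=0\}$. For $J\subseteq V$, let $W_J=\bigcup_{v\in J}W_v$.

Each component of $W_v$ covers $P_{\lk v}$. The latter is a closed, aspherical 3--manifold whose fundamental group has finite index in a right-angled Coxeter group; see \cite[Chapter 1]{Da}. By a theorem of Agol \cite[Theorems 2.2 and 5.1]{Ag}, a closed, aspherical 3--manifold whose fundamental group embeds in a finitely generated right-angled Coxeter group has a finite cover that fibres over the circle.

\begin{lemma}\label{lem:cover}
For every $\eps>0$ there is a connected finite cover $X\to P$, with $D$ vertices, such that:
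\begin{enumerate}
\item if $K\subseteq V$ is not a clique, then $X_K$ has at most $\eps D$ components;
\item $\dim H_1(W_J;\mathcal F)\le\eps D$ for every $J\subseteq V$ and every local system $\mathcal F$ on $W_J$ of one-dimensional vector spaces over a field.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an integer $n\ge2|V|^2/\eps$. The cyclic covers of a surface bundle that are dual to the fibre have fundamental groups of bounded rank. Hence each $P_{\lk v}$ has a connected cover $Y_v$, of some finite degree $d_v$, such that $\pi_1(Y_v)$ has rank at most $d_v/n$. If $a$ and $b$ are non-adjacent vertices, then $P_{\{a,b\}}$ is a circle; let $Y_{ab}$ be its connected $n$--fold cover. Choose a connected finite cover $X$ of $P$ such that all of the maps $X\to P_{\lk v}$ and $X\to P_{\{a,b\}}$ lift to $Y_v$ and $Y_{ab}$.

The complex $X_{\{a,b\}}$ is a disjoint union of circles. Each of them covers $Y_{ab}$, and so has at least $n$ vertices. If $a,b\in K$, then every component of $X_K$ contains such a circle. This proves (1).

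A component of $W_v$ of degree $d$ over $P_{\lk v}$ covers $Y_v$ with degree $d/d_v$. A subgroup of index $i$ in a group of rank $r$ has rank at most $ir$, so the fundamental group of this component has rank at most $d/n$. The degrees of the components sum to at most $D$. Whence
$$\dim H_1(W_v;\mathcal F)\le D/n.$$

If $v\ne w$, then $W_v\cap W_w$ is empty unless $v$ and $w$ are adjacent. In that case, every component of $W_v\cap W_w$ contains the centre of one of the $D/4$ two-dimensional cubes in the directions $v,w$. Choose non-adjacent vertices $a,b$ in the link of the edge $vw$. Letting $(t_a,t_b)$ vary and keeping the other coordinates fixed gives a circle in $W_v\cap W_w$ through any such centre. This circle covers $Y_{ab}$, and so passes through at least $n$ centres. Hence $W_v\cap W_w$ has at most $D/n$ components.

Now add the walls one at a time. For $v\notin J$, the Mayer--Vietoris sequence gives
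$$\dim H_1(W_{J\cup\{v\}};\mathcal F)\le\dim H_1(W_J;\mathcal F)+\frac Dn+|J|\,\frac Dn,$$
and (2) follows.
\end{proof}

\begin{proposition}\label{pro:ineq}
We have $\kappa(L)\ge\beta_1(M;\F)$ for every field $\F$. Moreover, $\kappa(K)\le\kappa(L)$ for every $K\subseteq V$ that is not a clique.
\end{proposition}

\begin{proof}
Take $X$ from Lemma \ref{lem:cover}, and write $b_i$ for Betti numbers over $\F$. For $K\ne V$, let $U_K=X\setminus X_K$. This is a 4--manifold, and it deformation retracts to $W_{V\setminus K}$. Indeed, put $s=\min_{v\notin K}|t_v|$, which is less than $1$ on $U_K$. For $v\notin K$ and $0\le\lambda\le1$, replace $|t_v|$ by $(|t_v|-\lambda s)/(1-\lambda s)$, keeping the sign of $t_v$, and lift this homotopy to $X$.

By Poincar\'e duality, $H^3(X,X_K;\F)=H^3_c(U_K;\F)$ is isomorphic to the first homology of $U_K$ with coefficients twisted by the orientation character. So Lemma \ref{lem:cover}(2) gives
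\begin{equation}\label{eq:small}
b_1(U_K)\le\eps D\qquad\text{and}\qquad b_3(X,X_K)\le\eps D.
\end{equation}
Taking $K=\emptyset$ shows that $b_3(X)\le\eps D$.

Let $U=U_\emptyset$. Every vertex of $X$ has link $M$, so $H_i(X,U;\F)$ is a sum of $D$ copies of $\widetilde H_{i-1}(M;\F)$. We therefore have an exact sequence
$$H_2(X;\F)\to H_1(M;\F)^{\oplus D}\to H_1(U;\F)\to H_1(X;\F)\to0.$$
It shows that $b_1(X)\le\eps D$ and $b_2(X)-b_1(X)\ge D\beta_1(M;\F)-\eps D$. By \eqref{eq:euler},
$$D\kappa(L)=\chi(X)\ge b_2(X)-b_1(X)-b_3(X)\ge D\beta_1(M;\F)-2\eps D.$$

Suppose next that $K\ne V$ is not a clique. Then $b_0(X_K)\le\eps D$ by Lemma \ref{lem:cover}(1), and $b_2(X_K)\le b_2(X)+\eps D$ by \eqref{eq:small}. Also $b_4(X_K)\le b_4(X)$, since $X$ is 4--dimensional. Hence
\begin{align*}
D\kappa(K)=\chi(X_K)&\le b_2(X)+b_4(X)+2\eps D\\
&\le\chi(X)+b_1(X)+b_3(X)+2\eps D\le D\kappa(L)+4\eps D.
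\end{align*}
Both claims follow on dividing by $D$ and letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
The inequality is the first part of Proposition \ref{pro:ineq}. Suppose $M\ne S^3$. If $H_1(M;\mathbb Z)\ne0$, then $\beta_1(M;\F)\ge1$ for some field $\F$, and so $\gamma_2(L)\ge16$.

Otherwise $\pi_1(M)$ is perfect. By geometrisation and Hempel's theorem \cite{He}, it is non-trivial and residually finite. It thus has a non-trivial finite perfect quotient, whose order $d$ is at least $60$. The lift $\widetilde L$ of $L$ to the corresponding cover is flag, and
$$0\le\gamma_2(\widetilde L)=d\,(\gamma_2(L)-16)+16.$$
Hence $\gamma_2(L)\ge16-16/60$, and $\gamma_2(L)$ is an integer.
\end{proof}

We now turn to the case $\gamma_2(L)=0$. Then $M=S^3$, and Proposition \ref{pro:ineq} gives
\begin{equation}\label{eq:star}
\kappa(K)\le0\quad\text{whenever $K$ is not a clique.}
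\end{equation}
Call $K$ \emph{level} if $\kappa(K)=0$. A level set is not a clique, and the star of any vertex is level. The following is the basic consequence of \eqref{eq:star}.
\begin{quote}
$(\ast)$ If $K$ is level and $x\notin K$, then either $K\cap\lk x$ is a clique, or both $K\cap\lk x$ and $K\cup\{x\}$ are level.
\end{quote}
Indeed, \eqref{eq:add} gives $\kappa(K\cup\{x\})=-\frac12\kappa(K\cap\lk x)$, and if $K\cap\lk x$ is not a clique, then both values of $\kappa$ are at most zero.

For distinct, non-adjacent vertices $x$ and $y$, let $C(x,y)=\lk x\cap\lk y$. Applying $(\ast)$ to $K=\st y$ shows that $C(x,y)$ is a clique or is level.

Call $K$ \emph{thin} if each of its vertices is non-adjacent to at most one other vertex of $K$. A thin set is a join of single vertices and non-adjacent pairs. So it is a clique or is level, and in either case $\kappa(K)\ge0$. Subsets of thin sets are thin.

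\begin{lemma}\label{lem:thin}
Suppose $\gamma_2(L)=0$ and that $C(x,y)$ is thin for every non-adjacent pair $x,y$. Then $L$ is the boundary of the 4--dimensional cross-polytope.
\end{lemma}

\begin{proof}
If every edge has degree four, then every vertex link has six vertices. Then $f_1=3f_0$, so $f_0=8$, and the conclusion follows. Hence assume that some edge $uv$ has degree $k\ge5$.

Let $K_0=\st u$. As long as there is a vertex $x_i\notin K_i$ for which $K_i\cap\lk x_i$ is not a clique, choose one and let $K_{i+1}=K_i\cup\{x_i\}$. Say the process ends with $K_r$. By $(\ast)$, every $K_i$ is level.

We claim that $K_i\cap\lk x$ is thin for all $i$ and all $x\notin K_i$. For $i=0$ this set is $C(u,x)$. For the inductive step, let $x\notin K_{i+1}$, and put
$$A=K_i\cap\lk x,\qquad A'=K_{i+1}\cap\lk x,\qquad E=A\cap\lk x_i.$$
There is nothing to prove if $A'=A$ or if $A'$ is a clique. Otherwise $A'=A\cup\{x_i\}$ is level by $(\ast)$, and \eqref{eq:add} gives $\kappa(E)=2\kappa(A)$.

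If $A$ is a clique, this says that $|E|=|A|-1$. So $A'$ has a single non-adjacent pair and is thin. If $A$ is not a clique, then $\kappa(E)=0$, and so $E$ contains non-adjacent vertices $a$ and $c$. Since $A$ is thin, all other vertices of $A$ are adjacent to both $a$ and $c$, and so is $x_i$. Thus $A'\setminus\{a,c\}$ lies in the thin set $C(a,c)$, and $A'$ is thin. This proves the claim.

Now consider $B_i=K_i\cap\lk v$. The complex $B_0$ is the cone with apex $u$ on the link of $uv$, so
$$\kappa(B_0)=\tfrac12\,(1-k/4)<0.$$
Either $B_{i+1}=B_i$, or $B_{i+1}=B_i\cup\{x_i\}$. In the second case $B_i\cap\lk x_i$ is thin by the claim, and \eqref{eq:add} gives $\kappa(B_{i+1})\le\kappa(B_i)$. Hence $\kappa(B_r)<0$.

No vertex $z\in\st v\setminus K_r$ is adjacent to a vertex $p\in K_r\setminus\st v$. For otherwise $z$ would be adjacent to the two non-adjacent vertices $v$ and $p$ of $K_r$, and the process would not have ended. Since $K_r\cap\st v$ is the cone on $B_r$, formula \eqref{eq:union} gives
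$$\kappa(K_r\cup\st v)=0+0-\tfrac12\kappa(B_r)>0.$$
This contradicts \eqref{eq:star}.
\end{proof}

\begin{lemma}\label{lem:planar}
Let $S$ be a flag 2--sphere, and let $C$ be an induced subcomplex that is level but not thin. Then every component of $S\setminus C$ is an open disc bounded by a square.
\end{lemma}

\begin{proof}
For a component $R$ of $S\setminus C$, let $\ell(R)$ be the number of sides of edges of $C$ that face $R$. If $C$ has $c_i$ simplices of dimension $i$, then
$$c_0-c_1+c_2+\sum_R\chi(R)=2\qquad\text{and}\qquad2c_1=3c_2+\sum_R\ell(R).$$
It follows that
$$0=8\kappa(C)=\sum_R\big(4\chi(R)-\ell(R)\big).$$

If $R$ is not a disc, its term is at most zero, and it is zero only if $C$ consists of two isolated vertices. If $R$ is a disc with $\ell(R)\le3$, then $C$ is a vertex, an edge or a triangle; this uses that $S$ is flag and $C$ is induced. All of these complexes are thin. So no term is positive, and every $R$ is a disc with $\ell(R)=4$.

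If the boundary walk of $R$ is not an embedded cycle, then $C$ is a path with two edges. If it is a cycle with a chord, then $C$ consists of two triangles with a common edge. Again these are thin, so the boundary of $R$ is a square.
\end{proof}

\begin{proposition}\label{pro:suspension}
Suppose $\gamma_2(L)=0$ and that every octahedron in $L$ is a vertex link. Then $L$ is the suspension of a flag 2--sphere.
\end{proposition}

\begin{proof}
The boundary of the cross-polytope is a suspension. So by Lemma \ref{lem:thin} we may assume that some $C=C(x,y)$ is not thin. It is then level. Let $S=\lk x$.

Suppose $C\ne S$. By Lemma \ref{lem:planar}, a component $R$ of $S\setminus C$ is a disc bounded by a square $Q$. The join $\{x,y\}*Q$ is an octahedron, and hence is the link of a vertex $z$. Then $z\in C$, and the star of $z$ in $S$ is a disc in $C$ bounded by $Q$. The other disc bounded by $Q$ must be $R$. So $C=Q\cup\{z\}$, which is thin; a contradiction.

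Hence $C=S$. Thus $L$ contains the 3--sphere $\{x,y\}*S$, and so equals it.
\end{proof}

An octahedron $O$ in a flag 3--sphere $L$ divides it into two balls $B_1$ and $B_2$. Each is an induced subcomplex and has at least one interior vertex. A ball with exactly one interior vertex is the star of that vertex; we call the ball \emph{large} if it has more than one. Coning off $O$ in $B_i$ gives a flag 3--sphere $L_i$, and $L$ is an octahedral sum of $L_1$ and $L_2$. Conversely, an octahedral sum of flag 3--spheres is a flag 3--sphere. Since $\kappa(O)=0$, formulas \eqref{eq:add} and \eqref{eq:union} give
\begin{equation}\label{eq:sum}
\gamma_2(L)=\gamma_2(L_1)+\gamma_2(L_2).
\end{equation}
By Theorem \ref{thm:bound}, if $\gamma_2(L)=0$, then $\gamma_2(L_1)=\gamma_2(L_2)=0$.

\begin{proposition}\label{pro:edge}
Suppose $\gamma_2(L)=0$ and that $L$ is not the boundary of the cross-polytope. Then some edge of $L$ lies in no square.
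\end{proposition}

\begin{proof}
Note that in a suspension $\{x,y\}*S$, a square containing $x$ or $y$ has them as opposite corners. So a square through an edge of $S$ lies in $S$.

If $L$ has no octahedron, then $L=\{x,y\}*S$ by Proposition \ref{pro:suspension}. In this case $S$ has no square, and any edge of $S$ will do. Otherwise some octahedron bounds a large ball, since $L$ is not the boundary of the cross-polytope. Among all large balls bounded by octahedra choose one, $B$, with the fewest vertices. Let $O=\partial B$.

\emph{Case 1: Some interior vertex $r$ of $B$ is adjacent to all four vertices of a square $Q\subset O$.} Write $O=\{b,d\}*Q$. Since $B$ is large, $r$ is not adjacent to both $b$ and $d$; say it is not adjacent to $b$. The disc $r*Q$ cuts $B$ into two balls. The one containing $b$ is bounded by the octahedron $\{b,r\}*Q$ and does not contain $d$. By the choice of $B$, it is the star of a vertex $z$.

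A square through the edge $zb$ would have the form $z,b,s,r$ with $s\notin\st z$. The vertex $s$ lies in $B$, because it is adjacent to $r$. But every neighbour of $b$ in $B$ lies on the same side of the disc $r*Q$ as $b$, and so in $\st z$. Hence $zb$ lies in no square.

\emph{Case 2: There is no such vertex.} Let $L_1=B\cup(u*O)$, where $u$ is a new vertex. Then $\gamma_2(L_1)=0$. No octahedron of $L_1$ contains $u$, since the vertex opposite $u$ would put us in Case 1. So an octahedron $O'\ne O$ of $L_1$ lies in $B$. The ball it bounds on the side away from $u$ is contained in $B$ and omits a vertex of $O$. By the choice of $B$, this ball is the star of an interior vertex of $B$. As $O=\lk u$, every octahedron of $L_1$ is a vertex link.

Proposition \ref{pro:suspension} now gives $L_1=\{x,y\}*S$. Since $B$ is large, $u$ is non-adjacent to at least two vertices. So $u\in S$, and $O=\{x,y\}*Q$ for the link $Q$ of $u$ in $S$. By the previous paragraph, any other square of $S$ is the link in $S$ of an interior vertex of $B$.

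We claim that some edge of $S$ has an endpoint in the interior of $B$ and lies in no square of $S$. If $Q$ is the only square of $S$, then any edge of $S$ at an interior vertex of $B$ will do. Otherwise there is an interior vertex $p$ of $B$ whose link in $S$ is a square $a,b,a',b'$. Suppose that both $pa$ and $pb$ lie in squares of $S$. Then there are paths $a,r,a'$ and $b,r',b'$ with $r$ and $r'$ outside the star of $p$. They lie in the disc complementary to this star and their endpoints are linked, so $r=r'$. Then $S$ has only six vertices, and $B$ is not large. This proves the claim.

Let $pq$ be an edge as in the claim, with $p$ in the interior of $B$. It lies in no square of $L_1$. Suppose $p,q,s,t$ is a square of $L$. Then $q,t\in B$, and so $s\notin B$. This forces $q,t\in O$. But then $p,q,u,t$ is a square of $L_1$; a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
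Suspensions have $\kappa=0$, so (2) implies (1) by \eqref{eq:sum}.

Assume (1). Then $M=S^3$ by Theorem \ref{thm:bound}. If every octahedron is a vertex link, then $L$ is a suspension by Proposition \ref{pro:suspension}. Otherwise some octahedron bounds two large balls. It expresses $L$ as an octahedral sum of two flag 3--spheres, each with $\gamma_2=0$ and with fewer vertices than $L$. So (2) follows by induction.

Crushing an edge $e=uv$ of degree $k$ in a flag triangulation removes one vertex and $k+1$ edges. The resulting complex $L/e$ therefore satisfies
\begin{equation}\label{eq:crush}
\gamma_2(L/e)=\gamma_2(L)-(k-4).
\end{equation}
Since the boundary of the cross-polytope has $\gamma_2=0$, this shows that (3) implies (1).

Finally, assume (1) and that $L$ is not the boundary of the cross-polytope. By Proposition \ref{pro:edge}, some edge $e=uv$ lies in no square. As observed in \cite{LN}, $L/e$ is then a flag 3--sphere. Indeed, $\st u\cup\st v$ is a ball, its boundary is an induced subcomplex because $e$ lies in no square, and crushing $e$ replaces the ball by the cone on its boundary. We have $k\ge4$, and $\gamma_2(L/e)\ge0$ by Theorem \ref{thm:bound}. So \eqref{eq:crush} gives $k=4$ and $\gamma_2(L/e)=0$. Now (3) follows by induction on the number of vertices.
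\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Theorem \ref{thm:bound} gives the lower bound $16k$. Triangulations attaining it are described in the next subsection.
\end{proof}

\subsection{Connected sums of copies of $S^2\times S^1$}

The following is a version of the handle construction in \cite{B+}. Start with the join of a 4--cycle and a $4k$--cycle. This is a flag 3--sphere with $\gamma_2=0$. Let $z_1,\dots,z_{2k}$ be alternate vertices of the second cycle. They are pairwise non-adjacent, and their links are octahedra.

Subdivide the six edges at $z_i$, one after another. Each has degree four when it is subdivided, so the triangulation remains flag and $\gamma_2$ is unchanged. Afterwards the link of $z_i$ is an octahedron in the interior of the previous star. Carry out this procedure twice for each $i$. The links of distinct vertices $z_i$ are then at least four edges apart.

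Delete the open stars of the $z_i$, and identify their links in pairs by isomorphisms chosen so that the result is orientable. By the bound on distances, no new cycle of length at most three is created. The result is thus a flag triangulation of the connected sum of $k$ copies of $S^2\times S^1$. Each of the $k$ pairs accounts for a loss of $8$ vertices and $24$ edges, and hence $\gamma_2=16k$.

\end{document}
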